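# Local existence for the sloshing of a liquid in an upright convex cylinder

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider gravity water waves in a container with vertical walls over a smooth convex region, such as a round glass. The free surface meets the wall at an angle that is at most $\pi/2$ and in general attains this value, which is critical for the regularity of the velocity. We prove local existence and uniqueness under the Taylor sign condition and compatibility conditions, and we construct solutions near any finite sum of linear sloshing modes. The velocity gradient is in general unbounded, but it grows at most like the square root of a logarithm. This is slow enough for a Nash–Moser iteration to converge.

## 1. Introduction

Let $\Sigma\subset\mathbb R^2$ be a bounded convex domain with smooth boundary. A perfect incompressible liquid fills the region
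$$\mathcal D_t=\{(x,x_3):\ x\in\Sigma,\ -1<x_3<\eta(t,x)\},\qquad \int_\Sigma\eta\,dx=0 .$$
The flow is irrotational, $v=\nabla\phi$, and Euler's equations read
$$\Delta\phi=0\ \text{ in }\mathcal D_t,\qquad \partial_n\phi=0\ \text{ on the wall and the bottom},\tag{1.1}$$
$$\partial_t\eta=\partial_3\phi-\nabla\eta\cdot\nabla_x\phi\quad\text{on }x_3=\eta,\tag{1.2}$$
$$p=0\quad\text{on }x_3=\eta,\qquad\text{where}\quad p=-\partial_t\phi-\tfrac12|v|^2-G .\tag{1.3}$$
Here $n$ is the outer normal and $G(t,x,x_3)$ is a smooth potential with
$$\partial_nG=0\quad\text{on the wall}.\tag{1.4}$$
The main example is gravity, $G=gx_3$ with $g>0$. We always take $\phi$ to be the finite energy solution of the Neumann problem (1.1)–(1.2), which is unique up to a function of $t$. The initial data are therefore $\eta$ and $\partial_t\eta$. We assume the Taylor sign condition
$$a=-\partial_3p\ge c_0>0\quad\text{on }x_3=\eta .\tag{1.5}$$

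The angle $\omega$ between the free surface and the wall is not at our disposal. Let $\kappa\ge0$ be the curvature of $\partial\Sigma$ and $v_\tau$ the horizontal velocity along the wall. On the contact line, Euler's equations give
$$a\,\partial_n\eta=\kappa v_\tau^2,\qquad \cos\omega=\partial_n\eta\,(1+|\nabla\eta|^2)^{-1/2}.\tag{1.6}$$
Thus $\omega\le\pi/2$, with equality wherever $v_\tau=0$. The potential contains a term $r^{\pi/\omega}$, where $r$ is the distance to the contact line. So the right angle is exactly the threshold at which the velocity may fail to be Lipschitz continuous.

The linear and weakly nonlinear theory of this problem is classical, see [BU, FT]. Weak singularities at the waterline are also known from second order diffraction theory [Sc]. For free surfaces that do not touch a wall, local existence was proved by Wu [W1, W2] and Lannes [La] in the irrotational case. Lindblad [L2] proved it with vorticity, building on [CL, L1].

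Much less is known with a contact line. Alazard, Burq and Zuily [ABZ] treated canals and basins with flat vertical walls, where reflection removes the wall. De Poyferré [P] proved a priori estimates for small angles, $\omega<\pi/4$ in three dimensions. With surface tension, Ming and Wang [MW] proved existence in two dimensions for acute angles; see [HLW] for compressible fluids. In [KW, W3, M] the coefficient $a$ may vanish at the corner. Lannes and Ming [LM] solved the linear problem in two dimensions for all angles, and they discuss the difficulty at a vertical wall. None of these results covers a curved vertical wall, and we know of no existence theorem without symmetry even for a circular cylinder.

Near $\partial\Sigma$ let $y$ be the distance to $\partial\Sigma$ and $s$ the arc length. We write $\eta\in\mathcal E^{5/3}$ if $\eta$ is smooth for $x\in\Sigma$ and
$$\eta=\eta_0(t,s)+y\,\eta_1(t,s)+\eta',\qquad |\partial_t^i\partial_s^j(y\partial_y)^k\eta'|\le C_{ijk}\,y^{5/3},\tag{1.7}$$
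with $\eta_0,\eta_1$ smooth. A solution is *regular* if $\eta\in\mathcal E^{5/3}$, $\min\eta>-1$ and $\partial_n\eta\ge0$. Initial data with these properties are *compatible* if they are the data of some $\eta^0\in\mathcal E^{5/3}$ with mean zero for which (1.3) holds to infinite order at $t=0$. This is the usual condition for a boundary problem, and every time slice of a regular solution satisfies it.

**Theorem 1.1.** *Suppose that the data are compatible and that (1.5) holds at $t=0$. Then for some $T>0$ there is a unique regular solution on $[0,T]$. It satisfies (1.5) with $c_0/2$ in place of $c_0$, and*
$$|\nabla v|\le C\big(\log(2+1/r)\big)^{1/2}.\tag{1.8}$$

No smallness is assumed. The next result supplies compatible data without symmetry.

**Theorem 1.2.** *Let $G=gx_3$ and $T>0$. Let $\eta_{\rm lin}$ be a finite sum of modes $e(x)\cos(t\sqrt{gk\tanh k}+c)$, where $-\Delta e=k^2e$, $k>0$ and $\partial_ne=0$. For all small $A>0$ there is a regular solution on $[0,T]$ with $\eta=A\eta_{\rm lin}+O(A^{3/2})$ in $C^1$.*

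The right side of (1.8) cannot be replaced by a constant.

**Theorem 1.3.** *Consider a regular solution with $G=gx_3$ that satisfies (1.5). Suppose that $\kappa>0$, $v_\tau=0$ and $\partial_s\eta\ne0$ at some time and some point of the contact line. Then $\nabla v$ is unbounded in every space-time neighborhood of that point. This happens in Theorem 1.2 for small $A$ if $\Sigma$ is a disk, $\eta_{\rm lin}$ is a single nonradial mode, and $T$ exceeds its period.*

We do not treat nonconvex containers, where (1.6) produces obtuse angles, or data that are not compatible.

The plan of the proof comes from Lindblad [L2]. One imposes the constraint exactly at every step of a Nash–Moser iteration, so that the linearized operator keeps its symmetry away from solutions. In Lagrangian coordinates this operator is an evolution equation for a normal operator that is positive on divergence free vector fields, and it is estimated by commuting with tangential Lie derivatives. Here the constraint is (1.1)–(1.2) and the equation to be solved is (1.3).

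The obstacle is that Lindblad's energy grows like $\exp\int\|\nabla v\|_\infty dt$, which is infinite in our case. We use three observations to get around it.

First, an approximate solution satisfies (1.6) approximately. The coefficient of the resonant term in the potential is then bounded by the square root of the distance to resonance, and this gives (1.8).

Second, we cut off the rough part of the velocity at distance $\rho$ from the wall. This changes the linearized operator by a power of $\rho$, while the energy grows only by $\exp(C\sqrt{\log 1/\rho})$. The balance is in the spirit of Yudovich [Y], and it gives an approximate inverse of the kind used by Zehnder [Z].

Third, the resulting correction is too rough at the wall to be used in the next step. We repair it by showing that the linearized operator is a multiplication operator plus an operator that improves the behavior at the wall.

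Section 2 contains the function spaces and the linearized operator, and states the main estimate. Section 3 treats the Neumann problem, by the method of Kondrat'ev [K]. In section 4 we prove (1.8) for approximate solutions. Sections 5 and 6 construct the approximate inverse, section 7 contains the iteration, and section 8 completes the proofs.

## 2. The function spaces and the linearized operator

Fix $\delta=1/30$. Let $\Omega=\Sigma\times(-1,0)$, with vertical coordinate $z$ and edge $\Gamma=\partial\Sigma\times\{0\}$. We use functions on both $\Sigma$ and $\Omega$.

On $\Sigma$ we extend $y$ to a smooth positive function and put $r=y$ and $\nabla_\perp=\partial_y$. On $\Omega$ we let $r$ be the distance to $\Gamma$ and $\nabla_\perp=(\partial_y,\partial_z)$. In both cases $Z$ denotes a member of a finite family of vector fields. The family consists of $\partial_t,\partial_s,r\nabla_\perp$ for small $r$, and spans all derivatives elsewhere.

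Let $\mathcal A^\mu$ be the space of functions for which all the norms $\sum_{|I|\le k}\sup r^{-\mu}|Z^If|$ are finite. For $\mu<0$ put $\mathcal E^\mu=\mathcal A^\mu$. For $\mu\in(0,1)\cup(1,2)$ let $\mathcal E^\mu$ consist of the sums of a function in $\mathcal A^\mu$ and a cut off polynomial in $y$, or in $(y,z)$, of degree less than $\mu$, with coefficients smooth in $(t,s)$. The norm $\|f\|_{\mu,k}$ is the $k$th norm of the first part plus the $C^k$ norms of the coefficients.

For $\mu>0$ these spaces are algebras. By integration in $r$, a function that is smooth for $r>0$ lies in $\mathcal E^\mu$ exactly when $\nabla_\perp f\in\mathcal E^{\mu-1}$. If $0<\nu<1$ and $\mu<1$, then
$$c_1\partial_t+c_2\partial_s+c_3\cdot\nabla_\perp:\ \mathcal E^\mu\to\mathcal E^{\mu+\nu-1},\qquad\text{for } c_1,c_2\in\mathcal E^\nu,\ c_3\in\mathcal A^\nu .\tag{2.1}$$
Integer exponents are avoided throughout.

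We work on a time interval $[-T_0,T]$, where $T_0$ is fixed and $0<T\le T_1$. Our functions depend on a large parameter $\theta\ge1/T$, which plays the role of a frequency. Constants never depend on $T$ or $\theta$. We write
$$f\prec\theta^b\ \text{ in }\mathcal E^\mu\qquad\text{if}\qquad\|f\|_{\mu,k}\le C_{k,\varepsilon}\,\theta^{\,b+k+\varepsilon}\ \text{ for all }k\ge0,\ \varepsilon>0,\tag{2.2}$$
and similarly in $\mathcal A^\mu$. We call $f$ *moderate* if (2.2) holds for some $b$. This is the form that tame estimates take here.

**Lemma 2.1.** *(i) If $f$ is moderate in $\mathcal E^\mu$ or $\mathcal A^\mu$ and (2.2) holds for $k=0$, then $f\prec\theta^b$ in that space. This also holds on $[0,T]$.*

*(ii) If $f$ is moderate in $\mathcal A^{\mu_0}$ and $|f|\le C_\varepsilon\theta^{b+\varepsilon}r^\mu$, then $f\prec\theta^b$ in $\mathcal A^{\mu'}$ for every $\mu'<\mu$.*

*(iii) If $\mu'<\mu$, each norm in $\mathcal A^{\mu'}$ is bounded by a constant times the sum of $\sup r^{-\mu}|f|$ and a norm in $\mathcal A^{\mu_0}$.*

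*Proof.* In the variables $t,s,\log r$ and the polar angle, the $Z$ are equivalent to coordinate derivatives. On cubes of side $1/\theta$ we have
$$\theta^{-k}|\nabla^kf|\le C(\sup|f|)^{1-k/K}\Big(\sum_{j\le K}\theta^{-j}\sup|\nabla^jf|\Big)^{k/K}.$$
Take $K$ large. For (iii) use cubes of fixed size. ∎

Let $\Pi$ subtract the mean over $\Sigma$, and define
$$\Phi(\eta)=\Pi\big(\partial_t\phi+\tfrac12|v|^2+G\big)\big|_{x_3=\eta},\qquad\text{where $\phi$ solves (1.1)–(1.2)}.\tag{2.3}$$
We must solve $\Phi(\eta)=0$, since the mean can be absorbed in $\phi$. Put $\lambda=\pi/\omega$. Fix $\eta^0\in\mathcal E^{5/3}$ with mean zero such that, on $[-T_0,T_1]$,
$$\min\eta^0>-1,\qquad\lambda\ge2-\delta/4,\qquad a\ge3c_0/4 .\tag{2.4}$$

A *perturbation* is a function on $\Sigma$ that has mean zero and vanishes for $t\le0$. We call $\eta$ *admissible* if $\eta-\eta^0$ is a perturbation with
$$\|\eta-\eta^0\|_{5/3,\sigma}\le c_*,\qquad \eta-\eta^0\prec1\ \text{ in }\mathcal E^{5/3}.\tag{2.5}$$
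Here $c_*$ is small. The integer $\sigma$ is fixed and exceeds the finitely many orders at which we need bounds uniform in $\theta$. The letter $m$ denotes a fixed integer, which may increase from line to line but never depends on $b$, $k$, or the number $N$ below.

On the free surface write $v=(V,B)$, with $V$ horizontal, and put
$$D_t=\partial_t+V\cdot\nabla,\qquad\hat D_th=\partial_th+\operatorname{div}(Vh).$$
For $w$ with mean zero, let $\mathcal Kw$ be the trace on $x_3=\eta$, normalized to have mean zero, of the solution of (1.1)–(1.2) with $w$ in place of $\partial_t\eta$.

**Lemma 2.2.** *We have*
$$\nabla\Phi(\eta)=D_tV+\nabla_xG+a\nabla\eta,\qquad a=D_tB+\partial_3G,\tag{2.6}$$
$$\Phi'(\eta)h=\Pi Lh,\qquad Lh=D_t\,\mathcal K\,\hat D_th+ah .\tag{2.7}$$

*Proof.* We have $-\nabla p=\partial_tv+v\cdot\nabla v+\nabla G$. By (1.2), $\partial_t+v\cdot\nabla$ restricts to $D_t$ on the surface. This gives (2.6).

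Let $\phi'$ be the variation of $\phi$ at a fixed point in space. It has finite energy, since by section 3 the pulled back potential is differentiable in parameters with values in $H^1$, and $\nabla v\in L^2$. For smooth $\psi$, vary the identity $\int_{\mathcal D_t}v\cdot\nabla\psi=\int_\Sigma\partial_t\eta\,\psi(x,\eta)\,dx$. Since $B=D_t\eta$ and $V$ is tangent to $\partial\Sigma$, we get
$$\int_{\mathcal D_t}\nabla\phi'\cdot\nabla\psi=\int_\Sigma(\hat D_th)\,\psi(x,\eta)\,dx .$$
So the trace of $\phi'$ is $\mathcal K\hat D_th$, up to a function of $t$. The variation of (2.3) is $\Pi(\partial_t\phi'+v\cdot\nabla\phi'+ah)$, which is (2.7). ∎

Formula (2.7) is a form of the shape derivative formula in [La]. It has no error term when $\Phi(\eta)\ne0$, because (1.2) holds exactly. The main step is the following approximate inverse.

**Theorem 2.3.** *Let $N\ge3$, let $\eta$ be admissible, and suppose that $\Phi(\eta)\prec\theta^{-N}$ on $[0,T]$. All estimates are in $\mathcal E^{5/3}$, for $\theta$ sufficiently large.*

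*(i) For every perturbation $f\prec\theta^b$ there is a perturbation $h\prec\theta^{b+m}$ with $\Phi'(\eta)h-f\prec\theta^{b+m-N}$.*

*(ii) If a perturbation $h\prec\theta^b$ satisfies $\Phi'(\eta)h\prec\theta^{b-N}$, then $h\prec\theta^{b+m-N}$.*

## 3. The estimates for the Neumann problem

Let $\chi\in C_0^\infty(-2,2)$ equal $1$ on $[-1,1]$. Let $\beta(z)$ vanish near $-1$ and equal $1$ near $0$, with $1+\beta'\eta^0>0$. We map $\Omega$ onto $\mathcal D_t$ by $x_3=\zeta(t,x,z)$, where
$$\zeta=z+\beta(z)\Big(\eta-\chi(y/y_1)\big(1-\chi(z/y)\big)\eta'\Big).\tag{3.1}$$
If $y_1$ and $c_*$ are small, then $\zeta_z\ge c>0$ and $\lambda\ge2-\delta/2$. Moreover $\zeta\in\mathcal E^{5/3}$ on $\Omega$, and $\zeta=z+\eta_0+y\eta_1+\chi(z/y)\eta'$ near $\Gamma$.

Consider (1.1)–(1.2) with $w$ in place of $\partial_t\eta$. Let $\varphi$ be the pull back of the normalized potential and $u$ the pull back of its gradient. Then
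$$\int_\Omega\gamma^{ab}\partial_a\varphi\,\partial_b\psi=\int_\Sigma w\,\psi|_{z=0},\qquad\psi\in H^1(\Omega),\tag{3.2}$$
where $\gamma\in\mathcal E^{2/3}$ is uniformly positive. In the coordinates $(y,s,z)$, with $\mathsf j=1-\kappa y$, the right side has density $\mathsf jw$, and
$$\gamma^{yy}=\mathsf j\zeta_z,\quad\gamma^{yz}=-\mathsf j\zeta_y,\quad\gamma^{ys}=0,\quad\gamma^{ss}=\frac{\zeta_z}{\mathsf j},\quad\gamma^{sz}=-\frac{\zeta_s}{\mathsf j},\quad\gamma^{zz}=\frac{\mathsf j(1+\zeta_y^2)+\zeta_s^2/\mathsf j}{\zeta_z}.$$
Time is only a parameter in this section. Any further parameter can be treated in the same way, by adding its derivative to the fields $Z$.

**Lemma 3.1.** *Let $w\in\mathcal A^\nu$ have mean zero, where $\nu>-1$. Then $Z^I\nabla\varphi\in L^2$ for all $I$, and $u\in\mathcal A^{-1}$. Each norm is bounded in terms of finitely many norms of $\eta$ and $w$, linearly in $w$. If $\eta$ is admissible and $w$ is moderate, then $u$ is moderate.*

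*Proof.* On each section $s=$ const, the trace of an $H^1$ function lies in every $L^q$, $q<\infty$. So the right side of (3.2) is bounded on $H^1$.

We commute with $\partial_t$ and with smooth fields tangent to the top and the wall, such as $\partial_s$, $y\partial_y$, $z\partial_z$. This is justified by difference quotients along their flows. For such a field, $Z\varphi$ solves (3.2) with $w$ replaced by its Lie derivative and with the extra term $-\int(\mathcal L_Z\gamma)\nabla\varphi\cdot\nabla\psi$ on the right. Hence the $L^2$ norm $n_k$ of all derivatives of $\nabla\varphi$ of order at most $k$ along these fields satisfies
$$n_k\le C\|w\|_{\mathcal A^\nu,k}+C\sum_{j<k}\|\gamma\|_{\mathcal A^0,k-j}\,n_j .$$
The remaining derivative is $r\partial_z$ where $|z|\le y$, and $r\partial_y$ where $|z|\ge y$. It is recovered by solving the equation for $\varphi_{zz}$ or $\varphi_{yy}$, inductively. Near the bottom $\zeta=z$, and we use even reflection. Sobolev's inequality on the sets $r\sim2^{-j}$ then gives $u\in\mathcal A^{-1}$.

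If $\eta$ is admissible, then $\nabla\zeta$ is bounded and moderate. So $\nabla\zeta\prec1$ and $\gamma\prec1$, and the last statement follows from the same inequalities. ∎

**Lemma 3.2.** *Let $q\in H^1$ solve $\Delta q=F$ in a plane sector of radius $1$ and opening $\omega\in[\omega_0,3\pi/4]$, where $\omega_0>0$, with normal derivative $H$ on the two sides. Suppose that*
$$r^2|(r\nabla)^jF|+r|(r\partial_r)^jH|\le\varpi(r),\qquad j\le k,$$
*where $k\ge2$ and $\varpi$ varies by a bounded factor on dyadic intervals. Then for $1\le j\le k$ and $r<1/8$,*
$$r^j|\nabla^jq|\le C\Big(r^\lambda\|q\|_{H^1}+\int_0^r\varpi\,\frac{d\varrho}{\varrho}+\int_r^1\Big(\frac r\varrho\Big)^{\lambda}\varpi\,\frac{d\varrho}{\varrho}\Big),\qquad\lambda=\frac\pi\omega .\tag{3.3}$$

*Proof.* Cut $q$ off near $r=1$; the resulting terms produce the first term in (3.3). Let $q_l(r)$ be the coefficient of $\cos(l\lambda\vartheta)$ in $q$, where $\vartheta$ is the polar angle. Then $(r\partial_r)^2q_l-(l\lambda)^2q_l=f_l$ with $|f_l|\le C\varpi$. The condition $q\in H^1$ and the compact support exclude the homogeneous solutions, so
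$$r q_0'=\int_0^rf_0\,\frac{d\varrho}\varrho,\qquad q_l=-\frac1{2l\lambda}\int_0^\infty\min\Big(\frac r\varrho,\frac\varrho r\Big)^{l\lambda}f_l\,\frac{d\varrho}\varrho\quad(l\ge1).\tag{3.4}$$
Since $\sum l^{-2}<\infty$, the mean square oscillation of $q$ on an annulus of size $r$ is bounded by the right side of (3.3). Now apply the Schauder estimates on the rescaled annulus. ∎

**Proposition 3.3.** *Let $-1<\nu'<\nu<1$, $\nu\nu'>0$ and $\nu'<1-\delta/2$. For every $k$ there is $k'$ such that*
$$\|u\|_{\nu',k}\le C\|w\|_{\nu,k'},\tag{3.5}$$
*where $C$ depends on $\|\eta\|_{5/3,k'}$. If $\eta$ is admissible and $w\prec\theta^b$ in $\mathcal E^\nu$, then $u\prec\theta^{b+m}$ in $\mathcal E^{\nu'}$.*

*Proof.* We improve the exponent in steps, starting from $u\in\mathcal E^{-9/8}$. Suppose $u\in\mathcal E^\mu$. Let $B_0(t,s)$ be the value of $u_3$ on $\Gamma$ if $\mu>0$, and let $B_0=0$ if $\mu<0$. Put
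$$\varphi^\sharp=\varphi-B_0\zeta,\qquad\xi=\varphi_s-B_0\zeta_s .$$
In the orthonormal frame associated with $y,s,x_3$ we have
$$u=\Big(\varphi^\sharp_y-\frac{\zeta_y}{\zeta_z}\varphi^\sharp_z,\ \ \frac1{\mathsf j}\Big(\xi-\frac{\zeta_s}{\zeta_z}\varphi^\sharp_z\Big),\ \ B_0+\frac{\varphi_z^\sharp}{\zeta_z}\Big).\tag{3.6}$$
The first component vanishes on the wall, so $\nabla_\perp\varphi^\sharp\in\mathcal A^\mu$. Also $\varphi,\xi\in\mathcal E^{1+\min(\mu,2/3)}$.

Fix $(t,s)$. Let $i,j$ run over $y,z$, and let $\gamma_0$ be the value of $\gamma$ on $\Gamma$. The function $\zeta$ is the pull back of the harmonic function $x_3$, and $\gamma^{yb}\partial_b\zeta=\gamma^{sb}\partial_b\zeta=0$, $\gamma^{zb}\partial_b\zeta=\mathsf j$. Also $\gamma^{yj}=\gamma_0^{yj}$ on the wall near $\Gamma$. Hence, in the quadrant $y>0>z$,
$$\gamma_0^{ij}\partial_i\partial_j\varphi^\sharp=F,\qquad\gamma_0^{yj}\partial_j\varphi^\sharp\big|_{y=0}=0,\qquad\gamma_0^{zj}\partial_j\varphi^\sharp\big|_{z=0}=H,\tag{3.7}$$
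where
$$\begin{aligned}F&=-\partial_i\big((\gamma-\gamma_0)^{ij}\partial_j\varphi^\sharp\big)-\partial_z(\gamma^{zs}\xi)-\partial_s(\gamma^{sb}\partial_b\varphi),\\ H&=\mathsf j(w-B_0)+\eta_s\xi/\mathsf j-(\gamma-\gamma_0)^{zj}\partial_j\varphi^\sharp .\end{aligned}\tag{3.8}$$
We have $\gamma_0^{yy}=1$, $\gamma_0^{yz}=-\eta_1$ and $\gamma_0^{zz}=1+|\nabla\eta|^2$. So a linear change of variables turns (3.7) into the Neumann problem in a sector whose opening is the contact angle $\omega$. By Lemma 3.1, $\varphi^\sharp$ is in $H^1$ on this sector.

Take $\mu_1\ne0$ with $-1<\mu_1\le\min(\mu+2/3,\nu)$ and $\mu_1<1-\delta/2$. By (3.8), $F\in\mathcal A^{\mu_1-1}$ and $H\in\mathcal E^{\mu_1}$. If $\mu_1>0$, subtract from $\varphi^\sharp$ a linear function with conormal derivatives $0$ and $H(0)$. Since $1+\mu_1<\lambda$, Lemma 3.2 with $\varpi=Cr^{1+\mu_1}$ gives $|\nabla_\perp^2\varphi^\sharp|\le Cr^{\mu_1-1}$. By (3.6),
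$$|\nabla_\perp u|\le C\big(|\nabla^2_\perp\varphi^\sharp|+r^{-1/3}|\nabla_\perp\varphi^\sharp|+|\nabla_\perp\xi|+|\xi|\big)\le Cr^{\mu_1-1}.$$
Lemmas 3.1 and 2.1(iii) now give $u\in\mathcal E^{\mu'}$ for every $\mu'<\mu_1$. Finitely many steps prove (3.5).

For the last statement, use (3.5) with $k=1$ and a slightly larger $\nu'$. Then apply Lemmas 3.1 and 2.1(ii) to $\nabla_\perp u$. ∎

In particular, for admissible $\eta$,
$$w\prec\theta^b\text{ in }\mathcal A^\nu\quad\Longrightarrow\quad\mathcal Kw\prec\theta^{b+m}\text{ in }\mathcal E^{1+\nu-\delta},\qquad -1+\delta<\nu<0.\tag{3.9}$$
Only finitely many exponents will be used, so $m$ and $\sigma$ can be fixed.

## 4. The estimates for the nonlinear map and for the velocity gradient

From now on $v$ also denotes its pull back to $\Omega$.

**Proposition 4.1.** *Let $\eta$ be admissible. Then $v$ and $a$ are moderate in $\mathcal E^{1-\delta}$ and $\mathcal E^{1-2\delta}$ respectively, their norms are bounded up to any order fixed before $\sigma$, and $a\ge c_0/2$. Moreover $\Phi(\eta)$ is moderate in $\mathcal E^{5/3}$. If $h\prec\theta^b$ is a perturbation in $\mathcal E^{5/3}$, then in that space*
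$$\Phi'(\eta)h\prec\theta^{b+m},\qquad\Phi(\eta+h)-\Phi(\eta)-\Phi'(\eta)h\prec\theta^{2b+m},\tag{4.1}$$
*the second estimate provided that $b\le-m$.*

*Proof.* Apply Proposition 3.3 with $w=\partial_t\eta$. The normal component of $V$ vanishes on $\partial\Sigma$, so by (2.1), $D_t$ maps $\mathcal E^\mu$ to $\mathcal E^{\mu-\delta}$ for $\mu<1$. The statements on $a$ and $\Phi$ then follow from (2.6).

The same argument applies to a family $\eta+\varsigma\tilde h$, with $0\le\varsigma\le1$ as a parameter. It shows that $v$, $a$ and $\Phi$ have two $\varsigma$-derivatives, bounded in the lowest norm, if $\|\tilde h\|_{5/3,\sigma}\le c_*$. In particular $a\ge c_0/2$ when $c_*$ is small.

Now take $\tilde h=c\,\theta^{-b-\sigma-1}h$ with $c$ small. The two $\varsigma$-derivatives of $\Phi$ are then also moderate, hence $\prec1$. Taylor's formula gives (4.1). ∎

The next result is where convexity is used.

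**Proposition 4.2.** *Let $\eta$ be admissible, and suppose that*
$$d=\sup_{[0,T]\times\partial\Sigma}\big(|\partial_y\Phi(\eta)|+|D_t\partial_y\Phi(\eta)|\big)$$
*is sufficiently small. With $\ell=\log(2+1/r)$ we have, on $[0,T]$,*
$$|\nabla v|\le Cr^{-Cd}\ell^{1/2},\qquad|Z\nabla v|\le Cr^{-Cd}\ell^{2}.\tag{4.2}$$

*Proof.* On $\partial\Sigma$ we have $D_t=\partial_t+v_\tau\partial_s$, and the inward component of $D_tV$ is $\mathfrak c=\kappa v_\tau^2\ge0$. So (2.6) and (1.4) give
$$a\eta_1=\partial_y\Phi-\mathfrak c,\qquad D_tv_\tau+a\eta_s+\partial_sG=\partial_s\Phi .\tag{4.3}$$
When $\Phi=0$, the first identity is (1.6). In general $\lambda-2$ equals $\mathfrak c-\partial_y\Phi$ times a factor bounded above and below by positive constants. Thus
$$\lambda-2\ge c\,\mathfrak c-Cd.\tag{4.4}$$

We return to (3.7), with $w=\partial_t\eta$ and $\mu=1-\delta$. By (3.8), $F\in\mathcal E^{1/2}$ and $H\in\mathcal E^{3/2}$. Also $H(0)=0$, since $\nabla_\perp\varphi^\sharp$ vanishes on $\Gamma$. On $\Gamma$ we have
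$$\xi=v_\tau,\qquad\xi_y=\partial_s(\eta_1B_0)-B_0\partial_s\eta_1=\eta_1\partial_sB_0,\qquad\partial_t\eta-B_0=-\eta_sv_\tau .$$
Differentiating (3.8), we find
$$H_y(0)=D_t\eta_1+2\kappa\eta_sv_\tau+\eta_1\eta_s\partial_sB_0 .\tag{4.5}$$
Put $q=\varphi^\sharp-F(0)y^2/2$. It solves (3.7) with interior data $O(r^{1/2})$, zero data on the wall, and data
$$\mathfrak m\,y+O(y^{3/2}),\qquad\mathfrak m=H_y(0)+\eta_1F(0),\tag{4.6}$$
on the top. The error terms obey the same bounds after applying powers of $r\nabla_\perp$.

Since $\kappa$ is smooth, periodic and nonnegative, $\kappa_s^2\le2\kappa\sup|\kappa_{ss}|$. Hence $|D_t\mathfrak c|+\kappa|v_\tau|\le C\sqrt{\mathfrak c}$, and (4.3) and (4.5) give
$$|\mathfrak m|\le C(\sqrt{\mathfrak c}+d).\tag{4.7}$$
We apply Lemma 3.2 with $\varpi=C(\sqrt{\mathfrak c}+d)r^2+Cr^{5/2}$. By (4.4),
$$\int_r^1\Big(\frac r\varrho\Big)^{\lambda-2}\frac{d\varrho}\varrho\le Cr^{-Cd}\min(\ell,1/\mathfrak c).$$
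Now $\sqrt{\mathfrak c}\,\min(\ell,1/\mathfrak c)\le\sqrt\ell$ and $d\,\ell\le Cr^{-d}$. Therefore
$$r^{j-2}|\nabla_\perp^j\varphi^\sharp|\le Cr^{-Cd}\ell^{1/2},\qquad1\le j\le6 .\tag{4.8}$$

Next differentiate (3.7) by $Z=\partial_t$ or $\partial_s$. The new data are $ZF$, $ZH$, and terms in which $Z$ falls on $\gamma_0$. By (4.8) they satisfy the hypothesis of Lemma 3.2 with $k=2$ and $\varpi=Cr^{2-Cd}\ell^{1/2}$. Since $\lambda\ge2-Cd$, we get $|\nabla_\perp^2Z\varphi^\sharp|\le Cr^{-Cd}\ell^{3/2}$.

These bounds and (3.6) prove (4.2). Indeed $\xi\in\mathcal E^{5/3}$, and second derivatives of $\zeta$ occur only multiplied by $\varphi_z^\sharp\in\mathcal A^{1-\delta}$. ∎

## 5. Lagrangian coordinates and the energy estimates for the truncated operator

In this section and the next we assume the hypotheses of Theorem 2.3. Put
$$\rho=\theta^{-N/\delta},\qquad\Lambda=(\log1/\rho)^{1/2}.$$
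Then $d\le C\theta^{2-N}$, so $\rho^{-Cd}$ is bounded. Moreover
$$e^{C\Lambda}\le C'\theta^\varepsilon\qquad\text{for all }C\text{ and all }\varepsilon>0,\tag{5.1}$$
where $C'$ depends on $C$, $\varepsilon$ and $N$. Let $V_0=\chi(y/y_1)v_\tau(t,s)\partial_s$ and
$$V_\rho=V-\chi(y/\rho)(V-V_0).$$
This field is smooth on $\overline\Sigma$ and tangent to $\partial\Sigma$, and
$$V_\rho\prec1\ \text{ in }\mathcal E^{1-\delta},\qquad V-V_\rho\prec\theta^{-N}\ \text{ in }\mathcal A^{1-2\delta}.\tag{5.2}$$
By (4.2) and its integral in $y$, we have on $[0,T]$
$$|\nabla V_\rho|\le C\Lambda,\qquad|Z\nabla V_\rho|\le C\Lambda^4 .\tag{5.3}$$
Both functions are moderate in $\mathcal A^0$, so both are $\prec1$ there, by Lemma 2.1(i).

Let $D_\rho,\hat D_\rho,L_\rho$ be the operators $D_t,\hat D_t,L$ with $V$ replaced by $V_\rho$. We leave $\mathcal K$ and $a$ unchanged.

Let $Y(t,\cdot)$ be the flow of $V_\rho$, with $Y(0,x)=x$, and let $J=\det\nabla Y$. Put
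$$X(t,x,z)=\big(Y,\ z+(1+z)\eta(t,Y)\big),\qquad\mathsf g=\frac{(\nabla X)^T\nabla X}{\det\nabla X},\qquad\mathsf a=\frac{a\circ Y}J .$$
Thus $X$ maps $\Omega$ onto $\mathcal D_t$. In the rest of this section $Z$ denotes the fields on $\Sigma$, extended to be independent of $z$.

**Lemma 5.1.** *On $[0,T]$, composition with $Y$ or $Y^{-1}$ preserves the relation $\prec\theta^b$ in every $\mathcal A^\mu$. The functions $J,\mathsf g,\mathsf a$, their inverses and their first $Z$-derivatives are $\prec1$ in the supremum norm. Moreover, as quadratic forms,*
$$|\partial_t\mathsf g|\le C\Lambda\,\mathsf g,\qquad|\partial_t\mathsf a|\le C\Lambda\,\mathsf a.\tag{5.4}$$

*Proof.* By (5.3), the flow between any two times has gradient at most $e^{C\Lambda}$. We also need its differential in the coordinates $(\log y,s)$. Let $\mathsf v=y^{-1}V_\rho\cdot\nabla y$. By (5.3),
$$|\mathsf v|+|y\partial_y\mathsf v|\le C\Lambda,\qquad|\partial_s\mathsf v|\le C\Lambda^4 .$$
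We have $\partial_t\log y(Y)=\mathsf v\circ Y$. So $y(Y)/y$ lies between $e^{\pm C\Lambda}$, and for a spatial field $Z$,
$$|\partial_tZ\log y(Y)|\le C\Lambda|Z\log y(Y)|+C\Lambda^4|ZY| .$$
By Gronwall's inequality, the differential of the flow between any two times is at most $e^{C\Lambda}$ in these coordinates too.

In the same coordinates, $V_\rho$ and its first derivatives are $\prec1$. A spatial derivative of $Y$ of order $k\ge2$ solves the linearized flow equation. Its source is a sum of products $\nabla^jV_\rho\,\nabla^{k_1}Y\cdots\nabla^{k_j}Y$ with $j\ge2$ and $\sum k_i=k$. By Duhamel's formula, (5.1) and induction, this derivative is $O(\theta^{k-1+\varepsilon})$. Time derivatives are given by the flow equation, and $Y^{-1}$ is the backward flow. The chain rule now proves the first statement.

The Euclidean gradient satisfies $\partial_t\nabla Y=(\nabla V_\rho\circ Y)\nabla Y$. The coefficient and its first $Z$-derivatives are $\prec1$, and the propagator is bounded by $e^{C\Lambda}$. The same induction shows that $\nabla Y$, its inverse and their first $Z$-derivatives are $\prec1$. This gives the second statement.

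Finally, $\partial_tX=\mathsf u\circ X$, where $\mathsf u=(V_\rho,\ (1+x_3)(1+\eta)^{-1}D_\rho\eta)$. By (5.2) and (2.1), $D_\rho\nabla\eta$ and $D_\rho a$ are bounded. Hence $|\nabla\mathsf u|\le C\Lambda$, and (5.4) follows. ∎

**Proposition 5.2.** *For every perturbation $f\prec\theta^b$ in $\mathcal E^{1-4\delta}$ there is a unique perturbation $h\in\mathcal E^{1-4\delta}$ with $\Pi L_\rho h=f$. It satisfies $h\prec\theta^{b+m}$ in this space.*

*Proof.* We first write the equation in the form used in [L1, L2]. Let $\mathcal V$ be the Hilbert space of divergence free fields $W\in L^2(\Omega)$ whose normal component vanishes on the wall and the bottom and equals some $W^n\in L^2(\Sigma)$ on the top. Every function with mean zero occurs as $W^n$. With $\tilde f=f\circ Y$ and $\dot W=\partial_tW$, consider
$$\int_\Omega\partial_t(\mathsf g\dot W)\cdot U+\int_\Sigma\mathsf a\,W^nU^n=\int_\Sigma\tilde f\,U^n\qquad\text{for all }U\in\mathcal V,\tag{5.5}$$
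with zero initial data. The second term is the form of Lindblad's normal operator.

Let $W$ be a solution that is smooth in time, and define $h$ by $W^n=J\,h\circ Y$. Testing with $U^n=0$ shows that $\mathsf g\dot W=\nabla\varphi$ for some $\varphi\in H^1$. Then $\mathsf g^{-1}\nabla\varphi$ is divergence free, with flux $\dot W^n=J(\hat D_\rho h)\circ Y$ through the top. So the trace of $\varphi$ is $(\mathcal K\hat D_\rho h)\circ Y$, up to a function of $t$. Testing with general $U$ gives $\Pi L_\rho h=f$.

Conversely, a solution $h$ gives a solution $W=\int_0^t\mathsf g^{-1}\nabla\varphi\,dt$ of (5.5). So uniqueness will follow from the energy estimate.

The Lie derivative of a vector density along a spatial field $Z$ is $\mathcal L_ZW=[Z,W]+(\operatorname{div}Z)W$. It preserves the conditions defining $\mathcal V$, and $(\mathcal L_ZW)^n=\operatorname{div}(ZW^n)$. For $\alpha=(l,I)$ put $|\alpha|=l+|I|$ and
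$$W_\alpha=\partial_t^l\mathcal L_Z^IW,\qquad E_\alpha=\int_\Omega\mathsf g\dot W_\alpha\cdot\dot W_\alpha+\int_\Sigma\mathsf a\,(W_\alpha^n)^2 .$$
We claim that
$$\sup_{[0,T]}E_\alpha^{1/2}\le C\theta^{\,b+1+|\alpha|+\varepsilon}.\tag{5.6}$$
We use induction on $|\alpha|$ and, for fixed $|\alpha|$, on $|I|$. Differentiating (5.5) gives
$$\int_\Omega\big(\partial_t(\mathsf g\dot W_\alpha)+l\dot{\mathsf g}\dot W_\alpha\big)\cdot U+\int_\Sigma\big(\mathsf aW_\alpha^n+l\dot{\mathsf a}W^n_{(l-1,I)}\big)U^n=\int_\Omega R_\alpha\cdot U+\int_\Sigma F_\alpha U^n .\tag{5.7}$$
Here $R_\alpha$ is a sum of terms $\mathsf g^{(j)}\dot W_{\alpha'}$. Apart from derivatives of $\tilde f$ of order at most $|\alpha|+1$, the functions $F_\alpha$ and $\dot F_\alpha$ are sums of terms $\mathsf a^{(j)}W^n_{\alpha'}$. The superscript denotes a Lie derivative of order $j\ge1$, and $j+|\alpha'|\le|\alpha|+1$.

The equality $|\alpha'|=|\alpha|$ occurs only when a single spatial field falls on the coefficient. In that case $\alpha'$ has fewer spatial fields than $\alpha$. So all these terms are covered by the induction hypothesis. By Lemma 5.1 the coefficients are $O(\theta^{j-1+\varepsilon})$. Hence $R_\alpha$, $F_\alpha$, $\dot F_\alpha$, $\dot{\mathsf a}W^n_{(l-1,I)}$ and $\ddot{\mathsf a}W^n_{(l-1,I)}$ are all $O(\theta^{b+1+|\alpha|+\varepsilon})$ in $L^2$.

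Take $U=\dot W_\alpha$ in (5.7). Integrate by parts in time in the boundary terms containing $F_\alpha$ and $W^n_{(l-1,I)}$. The terms quadratic in $W_\alpha$ that remain have coefficient $\dot{\mathsf g}$ or $\dot{\mathsf a}$, so (5.4) gives
$$E_\alpha(t)\le C_l\Lambda\int_0^tE_\alpha\,dt'+C\theta^{\,b+1+|\alpha|+\varepsilon}\sup_{[0,T]}E_\alpha^{1/2}.$$
Gronwall's inequality and (5.1) prove (5.6).

The same estimates construct the solution. For $I=\emptyset$ they hold for Galerkin approximations in $\mathcal V$, all of whose time derivatives vanish at $t=0$. This gives a solution that is smooth in time with values in $\mathcal V$. The flows of the spatial fields $Z$ preserve $\mathcal V$, and the estimates hold uniformly for difference quotients along them. So each $W_\alpha$ exists and is smooth in time with values in $\mathcal V$.

By (5.6), Sobolev's inequality on the sets $y\sim2^{-j}$, and Lemma 5.1, we have $h\prec\theta^{b+m}$ in $\mathcal A^{-1/2}$. To improve the exponent we use the equation in the form
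$$ah=f-\Pi D_\rho\mathcal K\hat D_\rho h+\frac1{|\Sigma|}\int_\Sigma ah\,dx,$$
together with (5.2), (2.1) and (3.9). First $\hat D_\rho h\in\mathcal A^{-1/2-\delta}$, which gives $h\in\mathcal E^{1/2-3\delta}$. Then $\hat D_\rho h\in\mathcal A^{-\delta}$, which gives $\mathcal K\hat D_\rho h\in\mathcal E^{1-2\delta}$ and $h\in\mathcal E^{1-4\delta}$. Each step costs a fixed power of $\theta$. ∎

## 6. The approximate inverse of the linearized operator

The solution in Proposition 5.2 need not lie in $\mathcal E^{5/3}$, so we must correct it. Let
$$a_0=\chi(y/y_1)\,a|_{\partial\Sigma}+1-\chi(y/y_1).$$
This function is smooth and positive, and $a-a_0\in\mathcal A^{1-2\delta}$. On functions with mean zero, the map $h\mapsto\Pi(a_0h)$ has the inverse $\mathcal If=(f-c(t))/a_0$, where $c(t)$ is chosen to make the mean zero. This inverse preserves the relation $\prec\theta^b$ in each $\mathcal E^\mu$, $\mu>0$. Define $\mathcal M$ by
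$$\Pi L=\mathcal I^{-1}+\mathcal M .\tag{6.1}$$

**Lemma 6.1.** *If $h\prec\theta^b$ is a perturbation in $\mathcal E^{1-4\delta}$, then $\mathcal Mh\prec\theta^{b+m}$ in $\mathcal E^{5/3}$.*

*Proof.* Write $h$ as a sum of two perturbations, one smooth on $\overline\Sigma$ and one in $\mathcal A^{1-4\delta}$. For the smooth part the claim follows from (4.1). So assume $h\in\mathcal A^{1-4\delta}$. Then $(a-a_0)h\in\mathcal A^{2-6\delta}\subset\mathcal A^{5/3}$.

Next, $w=\hat D_th\in\mathcal A^{1-5\delta}$. Let $\phi'$ be the corresponding harmonic function and $u=\nabla\phi'$. By Proposition 3.3, $u\in\mathcal E^{1-6\delta}$. The function $D_t\mathcal Kw$ is the trace of $P=\partial_t\phi'+v\cdot u$. Since $\nabla v$ and $\nabla u$ are symmetric,
$$\nabla P=(\partial_t+v\cdot\nabla)u+u\cdot\nabla v .$$

We express these two derivatives in the coordinates (3.1). The $\partial_y$ and $\partial_z$ coefficients of $\partial_t+v\cdot\nabla$ vanish on $\Gamma$, by (1.1) and (1.2), and lie in $\mathcal A^{1-\delta}$. Those of $u\cdot\nabla$ also vanish on $\Gamma$, because $u$ is tangent to the wall and $w=0$ on $\partial\Sigma$. They lie in $\mathcal A^{1-6\delta}$.

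By (2.1), $\nabla P\in\mathcal E^{1-7\delta}\subset\mathcal E^{2/3}$. The gradient of the trace of $P$ is $\nabla_xP+\partial_3P\,\nabla\eta$, which lies in $\mathcal E^{2/3}$. So $\Pi D_t\mathcal Kw\in\mathcal E^{5/3}$. Each step costs a fixed power of $\theta$. ∎

*Proof of Theorem 2.3.* We have
$$(L-L_\rho)h=D_t\mathcal K\operatorname{div}\big((V-V_\rho)h\big)+(V-V_\rho)\cdot\nabla\,\mathcal K\hat D_\rho h .$$
Let $h\prec\theta^b$ in $\mathcal E^{1-4\delta}$. By (5.2), the divergence is $\prec\theta^{b+m-N}$ in $\mathcal A^{-2\delta}$. By (3.9), $\mathcal K\hat D_\rho h\prec\theta^{b+m}$ in $\mathcal E^{1-2\delta}$. Using (3.9) and (2.1) once more, we get
$$\Pi(L-L_\rho)h\prec\theta^{b+m-N}\quad\text{in }\mathcal E^{1-4\delta}.\tag{6.2}$$

For (i), let $h_1$ solve $\Pi L_\rho h_1=f$, by Proposition 5.2. Put
$$e=\Pi(L-L_\rho)h_1,\qquad h=h_1-\mathcal Ie .$$
Since $\Pi Lh_1=f+e$, (6.1) gives
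$$h=\mathcal I(f-\mathcal Mh_1),\qquad\Pi Lh-f=-\mathcal M\mathcal Ie .$$
Both estimates now follow from Lemma 6.1 and (6.2).

For (ii), write $\Pi L_\rho h=\Pi Lh-\Pi(L-L_\rho)h$. By (6.2) and Proposition 5.2, $h\prec\theta^{b+m-N}$ in $\mathcal E^{1-4\delta}$. Then apply Lemma 6.1 to $h=\mathcal I(\Pi Lh-\mathcal Mh)$. ∎

## 7. The smoothing operators and the Nash–Moser iteration

In the last two sections we write $\|\cdot\|_k=\|\cdot\|_{5/3,k}$. There are operators $S_\vartheta$, $\vartheta\ge1$, that map perturbations to perturbations and satisfy
$$\|S_\vartheta h\|_{k+j}\le C\vartheta^j\|h\|_k,\qquad\|h-S_\vartheta h\|_k\le C\vartheta^{-j}\|h\|_{k+j},\qquad j,k\ge0.\tag{7.1}$$

To construct them, decompose $h$ as in (1.7). Mollify $h_0$, $h_1$ and $y^{-5/3}h'$ at scale $1/\vartheta$, using the coordinates $(\log y,s)$ near the boundary and a partition of unity. Then subtract the mean. In space, use a Schwartz kernel with integral one whose higher moments all vanish. In time, use such a kernel supported in $t\ge0$; it is obtained by averaging dilates of the function in [St, Ch. VI, §3.2]. Only past values then enter, and the constants do not depend on $T$.

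**Proposition 7.1.** *There is $N_0$ with the following property. For each $N\ge N_0$ there is $\theta(N)$, depending only on $N,\Sigma,T_0,T_1$, bounds for $\eta^0$ and $G$, and the constants in (2.4), such that the following holds. Suppose that $\Phi(\eta^0)$ vanishes to infinite order at $t=0$, and that*
$$\|\Phi(\eta^0)\|_0\le\theta^{-N}\ \text{ on }[0,T],\qquad\theta\ge\max(\theta(N),1/T).$$
*Then there is a perturbation $\eta-\eta^0\in\mathcal E^{5/3}$ such that $\Phi(\eta)=0$ on $[0,T]$ and $\|\eta-\eta^0\|_\sigma\le2\theta^{-3N/4}$.*

*Proof.* Put $\theta_0=\theta$, $\theta_{j+1}=\theta_j^{3/2}$ and $M_0=N$. We construct $\eta^j$ and integers $M_j\ge N$ such that $\eta^j$ is admissible at frequency $\theta_j$, with constants independent of $j$, and
$$\theta_j\ge\theta(M_j),\qquad\|\Phi(\eta^j)\|_0\le\theta_j^{-M_j}\ \text{ on }[0,T].\tag{7.2}$$

Assume this for some $j$. By Proposition 4.1 and Lemma 2.1, $\Phi(\eta^j)\prec\theta_j^{-M_j}$ on $[0,T]$. This function vanishes to infinite order at $t=0$, so its extension by zero to $t<0$ is a perturbation. Let $h^j$ be given by Theorem 2.3(i) with $f=-\Phi(\eta^j)$, and put
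$$\eta^{j+1}=\eta^j+S_{\theta_{j+1}}h^j .$$
Both $h^j$ and $S_{\theta_{j+1}}h^j$ are $\prec\theta_j^{-M_j+m}$. By (7.1), their difference is $\prec\theta_j^{-K}$ for every $K$. So Theorem 2.3 and (4.1) give $\Phi(\eta^{j+1})\prec\theta_j^{-2M_j+m}$ on $[0,T]$.

Take $N_0=8(m+\sigma+1)$. If $\theta(M)$ is chosen large enough for each $M$, these estimates imply
$$\|h^j\|_k+\|S_{\theta_{j+1}}h^j\|_k\le\theta_j^{-3M_j/4}\quad(k\le M_j/8),\qquad\|\Phi(\eta^{j+1})\|_0\le\theta_{j+1}^{-M_j-1}.\tag{7.3}$$
Put $M_{j+1}=M_j+1$ if $\theta_{j+1}\ge\theta(M_j+1)$, and $M_{j+1}=M_j$ otherwise. Then (7.2) holds for $j+1$.

By (7.3), $\|\eta^{j+1}-\eta^0\|_\sigma\le2\theta^{-3N/4}\le c_*$. By (7.1),
$$\|\eta^{j+1}-\eta^0\|_k\le C_k\theta_{j+1}^k\sum_{i\le j}\|h^i\|_0\le C_k\theta_{j+1}^k,$$
where $C_k$ depends only on the smoothing operators. So $\eta^{j+1}$ is admissible with the same constants.

Since $\theta_j\to\infty$, we have $M_j\to\infty$. By (7.3), $\eta^j$ converges in every norm, and the limit satisfies $\Phi(\eta)=0$ on $[0,T]$. ∎

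## 8. Proofs of the theorems

*Proof of Theorem 1.1.* Let $\eta^0$ be as in the definition of compatible data. By continuity, (2.4) holds if $T_0$ and $T_1$ are small. On $[0,T]$ we have $\|\Phi(\eta^0)\|_0\le C_KT^K$ for every $K$. So Proposition 7.1 applies with $N=N_0$ and $\theta=1/T$, for small $T$. The solution satisfies $a\ge c_0/2$ by Proposition 4.1, and $\partial_n\eta\ge0$ by (4.3). It satisfies (1.8) by Proposition 4.2 with $d=0$.

Let $\eta+h$ be a second regular solution with the same data. Translate time so that $0$ is the last time up to which $h$ vanishes. It suffices to show that $h=0$ on $[0,T]$ for some small $T$.

Suppose that $h=t^jh_j+O(t^{j+1})$ with $j\ge2$. Integrating (2.7) along the segment from $\eta$ to $\eta+h$ gives
$$0=j(j-1)\,t^{j-2}\,\mathcal K|_{t=0}\,h_j+O(t^{j-1}).$$
Since $\int h_j\mathcal Kh_j\,dx$ is a Dirichlet integral, $h_j=0$. Thus $h$ vanishes to infinite order at $t=0$.

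Extend $\eta$ smoothly to negative times and use it as $\eta^0$. Extend $h$ by zero. If $h\ne0$ on $[0,T]$ for every $T$, define $\theta$ by $\theta^{-N}=\|h\|_0$, with $N$ fixed and large. Then $\theta\ge1/T$ for small $T$, and $h\prec\theta^{-N}$ by Lemma 2.1. By (4.1), $\Phi'(\eta)h\prec\theta^{-2N+m}$. Theorem 2.3(ii) gives $h\prec\theta^{-2N+2m}$, which contradicts the definition of $\theta$ as $T\to0$. ∎

*Proof of Theorem 1.2.* We start from rest at time $-1$ and excite the wave by a force that is switched off at time $0$. Let $\beta_1(t)$ be smooth, equal to $0$ for $t\le-1$ and to $1$ for $t\ge0$. Let $\mathcal K_0$ be the operator $\mathcal K$ for $\eta=0$, so that $\mathcal K_0e=e/(k\tanh k)$ for each mode. Put
$$\eta^0=A\beta_1\eta_{\rm lin},\qquad G=gx_3-(\mathcal K_0\partial_t^2+g)\eta^0 .$$
Then $G$ satisfies (1.4), and $G=gx_3$ for $t\ge0$. Conditions (2.4) hold uniformly for small $A$.

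For the potential $gx_3$ we have $\Phi(0)=0$ and $\Phi'(0)=\mathcal K_0\partial_t^2+g$. Hence, for the potential $G$, we have $\|\Phi(\eta^0)\|_0\le CA^2$, and $\Phi(\eta^0)=0$ for $t\le-1$. Apply Proposition 7.1 on $[-1,T]$ with $\theta^{-N_0}=CA^2$. It gives a solution with $\|\eta-\eta^0\|_\sigma\le CA^{3/2}$. This solution is regular by (4.3). ∎

*Proof of Theorem 1.3.* By (4.3), on the contact line
$$\eta_1=-\kappa v_\tau^2/a,\qquad D_tv_\tau=-a\eta_s .$$
So $D_t\eta_1=2\kappa\eta_sv_\tau+O(v_\tau^2)$, and (4.5)–(4.6) give
$$\mathfrak m=4\kappa\eta_sv_\tau+O(v_\tau^2).\tag{8.1}$$
Since $D_tv_\tau\ne0$ at the given point, it is a limit of points $(t,s)$ where $v_\tau\ne0$. At these points $0<\lambda-2\le Cv_\tau^2$.

Suppose that $\nabla v$ is bounded near the given point. By (3.6), the function $q$ in (4.6) then satisfies $|q-q(0)|\le Cr^2$, uniformly in $(t,s)$. On the other hand, in (3.4) we have $f_1=c\,\mathfrak m\varrho^2+O(\varrho^{5/2})$, with $|c|$ bounded below. Since $\lambda>2$,
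$$\lim_{r\to0}r^{-2}q_1(r)=-\frac{c\,\mathfrak m}{\lambda^2-4}.$$
Hence $|\mathfrak m|\le Cv_\tau^2$. This contradicts (8.1) as $v_\tau\to0$.

For the last statement, take the mode $e(x)\cos(\nu t+c)$ with $\nu=\sqrt{gk\tanh k}$. Since $e$ is not radial, $e_s\ne0$ at some point of the circle. The solution in Theorem 1.2 satisfies, at that point,
$$\eta_s=Ae_s\cos(\nu t+c)+O(A^{3/2}),\qquad v_\tau=-\frac{Ag}{\nu}\,e_s\sin(\nu t+c)+O(A^{3/2}).$$
The second formula holds because $v$ is twice differentiable in $\eta$, by the proof of Proposition 4.1. For small $A$, $v_\tau$ therefore vanishes at a time when $\eta_s\ne0$. ∎
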